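\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sn}{sn}

\title[Orbifolds as Noncollapsed Ricci Limits]{Which Four-Dimensional Orbifolds Are Noncollapsed Ricci Limits?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bru\`e, Pigati, and Semola found a topological restriction on the singularities of a noncollapsed limit of manifolds with Ricci curvature bounded below. We show that for four-dimensional orbifolds there is no other restriction. A closed Riemannian $4$-orbifold is such a limit if and only if all of its isotropy groups preserve orientation, and then it can be approximated with no loss in a strict lower Ricci bound. We prove the corresponding statement for polyhedral Alexandrov spaces of dimension four.

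The main step is to show that the cone over any closed $3$-manifold with sectional curvature greater than $1$ is, outside a compact set, isometric to a complete smooth manifold with nonnegative Ricci curvature. In particular, the invariant $\delta_\Gamma$ that Zhou attached to a spherical space form $S^3/\Gamma$, and asked to compute, is always equal to $1$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{noncollapsed Ricci limit} of dimension $n$ is a (pointed) Gromov--Hausdorff limit of complete Riemannian $n$-manifolds with uniform lower bounds on the Ricci curvature and on the volume of the unit ball about the base point. Much is known about the structure of these spaces \cite{CC}. Much less is known about which spaces occur, even among orbifolds. In dimension four there is the following obstruction.

\begin{thm*}[Bru\`e--Pigati--Semola, \cite{BPS}]
If $\R\times C(Z)$ is a four-dimensional noncollapsed Ricci limit, where $C(Z)$ is the metric cone over $Z$, then $Z$ is homeomorphic to $S^2$.
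\end{thm*}

This says nothing about isolated singularities. Let $\Gamma\subset O(4)$ be a finite group acting freely on $S^3$, and let $S^3_\delta$ be the round sphere of radius $\delta$. Answering a question from \cite{BPS}, Zhou showed that the topology of $S^3/\Gamma$ is never an obstruction.

\begin{thm*}[Zhou, \cite{Zhou}]
For some $\delta=\delta(\Gamma)>0$ there is a complete $4$-manifold with $\Ric\geq0$ whose asymptotic cone is $C(S^3_\delta/\Gamma)$.
\end{thm*}

The cone that appears in an orbifold is the flat one, with $\delta=1$. This leads to the following invariant.

\begin{defn}[\cite{Zhou}]
We write $\delta_\Gamma\in(0,1]$ for the supremum of all $\delta$ for which the conclusion of Zhou's theorem holds.
\end{defn}

Zhou asked for the value of $\delta_\Gamma$, and in particular for which groups it equals $1$ \cite[Question 1.2]{Zhou}. The cases recorded there come from Ricci-flat manifolds. They are the subgroups of $SU(2)$ \cite{Kron} and the cyclic groups of type $\frac1{dn^2}(1,dnm-1)$ \cite{Suv,Wri}. We answer this question, and we determine all closed $4$-orbifolds that are noncollapsed Ricci limits. Their singularities need not be isolated.

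\begin{thmalph}\label{A}
Let $X$ be a closed connected Riemannian $4$-orbifold.
\begin{enumerate}
\item If some isotropy group of $X$ is not contained in $SO(4)$, then $X$ is not a noncollapsed Ricci limit.
\item If every isotropy group is contained in $SO(4)$ and $\Ric_X>K$, then $X$ is a noncollapsed Gromov--Hausdorff limit of closed smooth $4$-manifolds with $\Ric>K$.
\end{enumerate}
\end{thmalph}

For example, after rescaling the approximations, $S^4/\Gamma$ is a limit of smooth manifolds with $\Ric\geq3$ for every finite $\Gamma\subset SO(4)$. The Einstein problem behaves differently: Ozuch showed that a spherical orbifold with an $\R^4/\Z_2$ singularity is not a noncollapsed limit of smooth Einstein manifolds \cite{Ozuch}.

The proof also applies to polyhedra.

\begin{thmalph}\label{B}
Let $X$ be a finite connected simplicial complex, glued isometrically from geodesic $4$-simplices of constant curvature $\kappa_0$, which has curvature $\geq\kappa_0$ in the sense of Alexandrov. Then $X$ is a noncollapsed Ricci limit if and only if the link of every edge is a $2$-sphere. In that case, for every $K<3\kappa_0$, the approximating manifolds can be chosen closed and with $\Ric>K$.
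\end{thmalph}

Both results rest on the following theorem about cones.

\begin{thmalph}\label{Cthm}
Let $(Z,h)$ be a closed connected Riemannian $3$-manifold with $\sec>1$. There is a complete smooth $4$-manifold with $\Ric\geq0$ that is isometric to $C(Z,h)$ outside a compact set.
\end{thmalph}

When $Z$ is simply connected this is an easy consequence of a theorem of Deruelle \cite{Der}. The new content is in the case of a nontrivial fundamental group.

\begin{coralph}\label{D}
Let $\Gamma\subset O(4)$ be finite.
\begin{enumerate}
\item If $\Gamma$ acts freely on $S^3$, then $\delta_\Gamma=1$.
\item The flat cone $\R^4/\Gamma$ is a tangent cone of a four-dimensional noncollapsed Ricci limit if and only if $\Gamma\subset SO(4)$.
\end{enumerate}
\end{coralph}

\begin{remark*}
Zhou also asked whether $\delta_\Gamma=1$ forces the existence of a Ricci-flat manifold asymptotic to $\R^4/\Gamma$. We do not decide this. By Corollary \ref{D}, it would require such a manifold for every $\Gamma$ acting freely. We also leave open whether $\sec>1$ can be weakened to $\Ric>2$ in Theorem \ref{Cthm}.
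\end{remark*}

Our method comes from the work of El-Hasan, Phelan, and Wilhelm \cite{EPW}, which builds on \cite{PW}. They rescale the fibers of a Riemannian submersion by a function on the base. The function is chosen so that its first derivatives have a negligible effect on curvature, while its Hessian is large and has a controlled sign. We apply this to the circles that wind around a codimension-two cone singularity. Our function is not $C^1$-small, since it has to change the cone angle by a definite factor. However, its derivative is small compared with the reciprocal of the length of the circles, and this is enough. We can therefore use Ricci-flat spaces with cone angles less than $2\pi$ as models, and these exist for every $\Gamma$.

Several other ingredients have precedents. The induction on $|\Gamma|$ through partial resolutions follows \cite{Zhou}. Ricci-flat metrics with cone angles on resolutions were studied by de Borbon and Spotti \cite{dBS}, although we need only the classical examples of \cite{EH,GH}. Bazaikin and Matvienko smoothed torus-invariant singular metrics while keeping positive Ricci curvature \cite{BM}. Convex hypersurfaces were used to smooth vertices of three-dimensional polyhedra in \cite{LMPS}.

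Section \ref{s2} fixes notation, proves the necessity statements, and collects the results that we quote. Section \ref{s3} constructs the warping function. Section \ref{s4} gives a method for removing isolated conical points, and Section \ref{s5} verifies that it applies to all of the cones in Theorem \ref{Cthm}. We define the metric that proves Theorem \ref{A} in Section \ref{s6} and analyze it in Section \ref{s7}, which ends with the proofs of Theorem \ref{B} and Corollary \ref{D}.

\section{Notation and Preliminary Results}\label{s2}

We write $\Ric>K$ for $\Ric>Kg$. On a singular space, curvature bounds refer to the regular part. Second fundamental forms are taken with respect to the outward normal, so the unit ball has $\II$ equal to its boundary metric. For $\kappa>0$ we set $\sn_\kappa(r)=\sin(\sqrt\kappa\, r)/\sqrt\kappa$.

\subsection{The obstruction}\label{obs}
A tangent cone of a noncollapsed Ricci limit is again such a limit. Suppose that an isotropy group of a $4$-orbifold contains an element $\gamma\in O(4)$ with determinant $-1$. Then $\gamma$ fixes a nonzero vector. At a nearby point in the direction of this vector, the tangent cone is $\R\times C(S^2/G)$, where $G\subset O(3)$ contains $\gamma$. The quotient $S^2/G$ is a disc or a projective plane. So Part 1 of Theorem \ref{A} follows from the theorem of Bru\`e, Pigati, and Semola.

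The same argument gives the ``only if'' statement in Corollary \ref{D}. It also gives the one in Theorem \ref{B}, since the tangent cone at an interior point of an edge is $\R\times C(\text{link})$.

\subsection{Warped products and conformal changes}
The curvature operator of $dr^2+f(r)^2h$ preserves the splitting into radial and tangential bivectors, and
\begin{equation}\label{warp}
\sec(\partial_r,Y)=-\frac{f''}{f},\qquad \sec(Y,Y')=\frac{\sec_h(Y,Y')-(f')^2}{f^2}.
\end{equation}
In particular, if $h$ has dimension $2$ or $3$ and $\sec_h\geq\delta^2$, then $dr^2+\delta^2\sn_\kappa^2(r)\,h$ has $\sec\geq\kappa$.

We will often \emph{narrow} a cone $dr^2+\sn_\kappa^2(r)\,h$ with $\sec_h\geq1$. This means that we multiply $\sn_\kappa$ by $\delta+(1-\delta)\zeta(r)$. Here $\zeta$ is a fixed cutoff that vanishes near $0$ and equals $1$ outside a small interval, and $\delta<1$ is close to $1$. Where $\zeta=0$, the new metric has $\sec\geq\kappa$. Elsewhere it converges in $C^2$ to the old one as $\delta\to1$. So narrowing preserves any lower bound $\sec>\kappa'$ with $\kappa'<\kappa$. In dimension four it preserves any lower bound $\Ric>K$ with $K<3\kappa$.

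In dimension four, on compact sets,
\begin{equation}\label{conf}
\Ric(e^{-2tu}g)=\Ric(g)+t\,Du+O(t^2),\qquad Du:=2\Hess u+(\Delta u)g.
\end{equation}

\subsection{Results from the literature}
We use the following three theorems.

\begin{thm*}[Perelman, \cite{Per}; see also \cite{BWW}]
Suppose that two manifolds with $\Ric>0$ are glued along isometric compact boundary components, and that the sum of the two second fundamental forms is positive definite. Then the glued metric can be smoothed, in an arbitrarily small neighborhood of the gluing hypersurface, to a metric with $\Ric>0$.
\end{thm*}

\begin{thm*}[Deruelle, \cite{Der}; Gianniotis--Schulze, \cite{GS}]
Let $(Z,h)$ be a closed connected $3$-manifold with $\sec>1$. There is a complete Riemannian orbifold $(N,g)$ with at most one singular point that has nonnegative curvature operator, is smoothly asymptotic to $C(Z,h)$, and carries a function $u$ with $\Hess u=\Ric+\frac12g$.
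\end{thm*}

Deruelle constructs this expanding soliton, and proves that it is unique, when $Z$ is simply connected. The general case is its quotient by $\pi_1(Z)$, which is treated in \cite{GS}.

\begin{thm*}[Pogorelov, \cite{Pog}]
A smooth metric on $S^2$ with curvature greater than $1$ is induced by a smooth embedding onto a strictly convex surface in an open hemisphere of the unit $S^3$.
\end{thm*}

The next lemma is a standard local deformation principle; compare \cite{GY,BH}.

\begin{lemma}\label{jet}
Let $S$ be a submanifold of $(U,g_0)$, where $\Ric(g_0)>K$. Let $g_1$ be a metric near $S$ that agrees with $g_0$ to first order along $S$ and has $\Ric(g_1)>K$ along $S$. Suppose that $g_1=g_0$ near the complement of a compact subset of $S$. Then there is a metric $g$ with $\Ric(g)>K$ that equals $g_1$ near $S$, equals $g_0$ outside an arbitrarily small neighborhood of that compact set, and is arbitrarily $C^1$-close to $g_0$. It is invariant under all common symmetries of $g_0$, $g_1$, and $S$.
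\end{lemma}

\begin{proof}
Let $r$ be the distance to $S$. Choose a cutoff $\chi(r)\in[0,1]$ that equals $1$ near $0$, vanishes for $r\geq\epsilon$, and satisfies $r|\chi'|+r^2|\chi''|\leq\epsilon$. Set $g=g_0+\chi(g_1-g_0)$. Since $g_1-g_0=O(r^2)$, the $2$-jet of $g$ differs by $O(\epsilon)$ from the corresponding convex combination of the $2$-jets of $g_0$ and $g_1$. The Ricci tensor is affine in the second derivatives of the metric, so
\[
\Ric(g)=(1-\chi)\Ric(g_0)+\chi\Ric(g_1)+O(\epsilon).\qedhere
\]
\end{proof}

\section{Construction of the Warping Function}\label{s3}

We begin with a function of one variable.

\begin{lemma}\label{fn}
For $\beta\in(0,1]$, $\epsilon\in(0,\frac12)$, and $s>0$, set
\[
\Phi(t)=1+(\beta^{-1}-1)\left(1+s^{-2}e^{2t}\right)^{-\epsilon/2}\qquad\text{and}\qquad q=-\Phi'.
\]
Then $1\leq\Phi\leq\beta^{-1}$, and
\begin{equation}\label{Phi}
0\leq q\leq\epsilon/\beta,\qquad|\Phi''|\leq2q,\qquad\Phi''+\Phi'\leq-q/2.
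\end{equation}
For fixed $\epsilon$ and $s\to0$, we have $\Phi\to1$ in $C^2$ on compact intervals, and $e^t(\Phi-1)\to0$ uniformly on each half-line $(-\infty,t_0]$.
\end{lemma}

\begin{proof}
Let $y=e^{2t}/(s^2+e^{2t})\in(0,1)$. Then
\[
q=\epsilon y(\Phi-1)\qquad\text{and}\qquad\Phi''=-q\bigl(2(1-y)-\epsilon y\bigr),
\]
which gives \eqref{Phi}. The convergence statements follow from $\Phi-1\leq\beta^{-1}s^\epsilon e^{-\epsilon t}$.
\end{proof}

Now let $(U,g)$ be a Riemannian manifold with an isometric circle action, generated by a Killing field $\xi$ of period $2\pi$. Assume that the fixed set $S$ has codimension two and that the action is free on $U\setminus S$. Choose local coordinates $x$ on $S$ and polar coordinates $(r,\vartheta)$ in the normal planes, so that $\xi=\partial_\vartheta$. By invariance and the Gauss Lemma,
\begin{equation}\label{form}
g=dr^2+\gamma+r^2e^{2b}(d\vartheta+\alpha)^2.
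\end{equation}
Here $\gamma=\gamma_{ij}dx^idx^j$, $\alpha=\alpha_idx^i$, and $b$ depend smoothly on $(x,r^2)$, and $b$ vanishes at $r=0$. Conversely, every such expression is a smooth metric when $\vartheta$ has period $2\pi$.

If we give $\vartheta$ the period $2\pi\beta$ instead, then $g$ has cone angle $2\pi\beta$ along $S$. We denote this space by $U_\beta$, with smooth structure given by the polar coordinates $(r,\vartheta/\beta)$. We only use this notation locally along $S$.

Let $\sigma$ be an invariant function for which $\sigma/|\xi|^2$ extends to a smooth positive function. Fix a cutoff $\chi(\sigma)\in[0,1]$ that equals $1$ near $\sigma=0$ and has small support. We rescale the orbits by setting
\begin{equation}\label{gF}
F=1+\chi(\sigma)\left(\Phi(\tfrac12\log\sigma)-1\right),\qquad g_F=g+(F^2-1)\frac{\xi^\flat\otimes\xi^\flat}{|\xi|^2}.
\end{equation}

\begin{prop}\label{smooth}
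The metric $g_F$ is smooth on $U_\beta$. Let $C\subset U$ be compact. If $\epsilon$ is sufficiently small, and $s$ is sufficiently small in terms of $\epsilon$, then the following hold over $C$.
\begin{enumerate}
\item If $\Ric(g)>K$, then $\Ric(g_F)>K$.
\item If $\dim U\leq3$, the distribution $\xi^\perp$ is integrable, and $\sec(g)>K$, then $\sec(g_F)>K$.
\end{enumerate}
\end{prop}

\begin{proof}
With $\vartheta=\beta\vartheta'$ we have
\[
g_F=dr^2+\gamma+r^2(\beta Fe^b)^2(d\vartheta'+\alpha/\beta)^2.
\]
The function $\beta Fe^b$ is smooth in $(x,r^2)$ and equals $1$ at $r=0$. So $g_F$ is again of the form \eqref{form}, and it is smooth.

Away from $S$, we have $g_F\to g$ in $C^2$ as $s\to0$. It therefore suffices to work near $S$, where $\chi=1$. Write $g=\hat g+a^2\theta^2$, where
\[
\hat g=dr^2+\gamma,\qquad a=re^b,\qquad\theta=d\vartheta+\alpha,\qquad\Omega=d\theta.
\]
Let $e_0$ be the unit vertical vector and let $Y$ be horizontal. With all derivatives taken in $\hat g$, the Ricci tensor of a circle submersion is given by the following formulas (see \cite[Chapter 9]{Besse}):
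\begin{equation}\label{KK}
\begin{aligned}
\Ric(Y,Y)&=\widehat{\Ric}(Y,Y)-a^{-1}\Hess a(Y,Y)-\tfrac12a^2|\iota_Y\Omega|^2,\\
\Ric(e_0,e_0)&=-a^{-1}\Delta a+\tfrac14a^2\textstyle\sum_{i,j}\Omega_{ij}^2,\\
\Ric(e_0,Y)&=\pm\tfrac12\bigl(a\operatorname{div}\Omega(Y)+3\Omega(\nabla a,Y)\bigr).
\end{aligned}
\end{equation}
The metric $g_F$ is obtained by replacing $a$ with $Fa$. The tensors $\hat g$ and $\Omega$ are smooth up to $r=0$, and $\iota_{\partial_r}\Omega=O(r)$. Here and below, constants are independent of $\epsilon$ and $s$.

Write $t=\frac12\log\sigma=\log r+c$, where $c$ is smooth in $(x,r^2)$. Then $|dF|=O(q/r)$. We compare the two Ricci tensors in corresponding orthonormal frames. The terms of \eqref{KK} that contain $\Omega$ change by
\begin{equation}\label{err}
O\bigl(r(F-1)+q\bigr).
\end{equation}
The remaining terms change by $-Q(Y,Y)$ and $-\operatorname{tr}Q$, where
\[
Q=\frac{\Hess(Fa)}{Fa}-\frac{\Hess a}{a}
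=\frac1F\Bigl(\Phi''dt^2+\Phi'\bigl(\Hess t+dt\otimes d\log a+d\log a\otimes dt\bigr)\Bigr).
\]
Both $dt$ and $d\log a$ equal $dr/r+O(1)$, and $\Hess t=-dr^2/r^2+O(1)$. So for a unit vector $Y$ with $w=|dr(Y)|/r$, the inequalities \eqref{Phi} give
\begin{align*}
-F\,Q(Y,Y)&\geq-(\Phi''+\Phi')w^2-C_1q(w+1)\\
&\geq q\left(\tfrac12w^2-C_1w-C_1\right)\geq-C_2\epsilon.
\end{align*}
Thus $-Q\geq-C_2\epsilon\,\hat g$. By Lemma \ref{fn}, the error \eqref{err} is $O(\epsilon)$ once $s$ is small. Hence the Ricci tensor decreases by at most $O(\epsilon)$ in every direction, which proves Part 1.

In Part 2 we have $\Omega=0$. The curvature operator then equals that of $\hat g$ on horizontal bivectors and $-a^{-1}\Hess a$ on the bivectors $e_0\wedge Y$. So it also decreases by at most $O(\epsilon)$. In dimension at most three, lower bounds on the curvature operator and on the sectional curvature are equivalent.
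\end{proof}

\section{Method to Remove Conical Points}\label{s4}

Throughout this section, $(Z,h)$ is a closed connected $3$-manifold with $\Ric_h\geq2$.

\begin{defn}
Let $\delta\in(0,1)$. A \emph{$\delta$-cap} of $(Z,h)$ is a compact connected Riemannian $4$-orbifold $W$ with $\Ric>0$ and finitely many singular points, whose boundary has a collar
\[
\bigl([r_1,r_2]\times Z,\ dr^2+f(r)^2h\bigr),\qquad\partial W=\{r=r_2\},
\]
with $f''<0$ and $\delta<f'<1$. The cap is \emph{smooth} if it has no singular points.
\end{defn}

\begin{lemma}\label{collar}
Let $W_j$ be compact connected $4$-orbifolds with $\Ric>0$, finitely many singular points, and smooth boundary $Z$. Suppose that the boundary metrics $h_j$ converge to $h$ in $C^2$ and that $\II_j\to h$ uniformly. Then for each $\delta\in(0,1)$ and all large $j$, we can attach a collar to $W_j$ to obtain a $\delta$-cap of $(Z,h)$ with the same singular points.
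\end{lemma}

\begin{proof}
Choose $f$ on $[0,1]$ with $f(0)=1$, $f''<0$, and $\delta<f'<1$. By \eqref{warp}, the metric $dr^2+f^2h$ has $\Ric>0$. Let $\chi(r)$ equal $1$ near $0$ and $0$ near $1$. For large $j$, the metric
\[
dr^2+f^2\bigl(\chi h_j+(1-\chi)h\bigr)
\]
also has $\Ric>0$, and $\II_j>f'(0)h_j$. Perelman's theorem lets us glue it to $W_j$ along $r=0$.
\end{proof}

\begin{lemma}\label{insert}
Let $\kappa>\max\{0,K/3\}$. Suppose that a space with $\Ric>K$ has, near a point $p$, the metric
\[
dr^2+\delta^2\sn_\kappa^2(r)\,h,\qquad\delta\in(0,1),
\]
and that $(Z,h)$ has a smooth $\delta$-cap $W$. Then we can replace an arbitrarily small ball about $p$ by a rescaled copy of $W$ of arbitrarily small diameter, so that the result is smooth there and has $\Ric>K$.
\end{lemma}

\begin{proof}
Fix $\kappa'$ with $\max\{0,K/3\}<\kappa'<\kappa$. Rescale $W$ so that its boundary metric is $\lambda^2h$. This does not change the slope of the warping function of the collar. For small $\lambda$, the rescaled cap has $\Ric>K$, and its warping function satisfies
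\begin{equation}\label{ode}
f''+\kappa'f<0.
\end{equation}
The function $\delta\sn_\kappa$ satisfies \eqref{ode} as well.

Attach the cap at the small radius where $\delta\sn_\kappa(r)=\lambda$. There the slope drops from a value greater than $\delta$ to a value less than $\delta$. So near the junction the warping function is the minimum of two smooth solutions of \eqref{ode}. A regularized minimum is smooth and still satisfies \eqref{ode}. It also satisfies $0<f'\leq\delta_1$, with $\delta_1<1$ independent of $\lambda$.

By \eqref{warp}, near the junction the radial Ricci curvature exceeds $3\kappa'>K$. The tangential Ricci curvatures exceed $2(1-\delta_1^2)/f^2$, which is greater than $K$ when $\lambda$ is small.
\end{proof}

\begin{lemma}\label{point}
Let $p$ be an isolated singular point with isotropy group $\Gamma$ in a $4$-orbifold with $\Ric>0$. Suppose that the round $S^3/\Gamma$ has smooth $\delta$-caps for all $\delta\in(0,1)$. Then we can change the orbifold in an arbitrarily small ball about $p$ so that it is smooth there and has $\Ric>0$.
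\end{lemma}

\begin{proof}
In normal coordinates on a uniformizing chart, the metric agrees at $p$, to first order, with the metric of constant curvature $1$. By Lemma \ref{jet}, we may assume that the two are equal near $p$. Now narrow the cone at $p$ and apply Lemma \ref{insert}.
\end{proof}

\section{Verification for Positively Curved Links}\label{s5}

We first treat the round space forms. The following observation gives strictly positive Ricci curvature on our models.

\begin{lemma}\label{positive}
Let $\Psi$ be a smooth function on a Riemannian $4$-manifold with $\Ric\geq0$, and let $C$ be a compact subset. Suppose that $\Hess\Psi\geq0$ and $\Delta\Psi>0$ at each critical point in $C$. If $N$ is large and $t>0$ is small in terms of $N$, then $\exp(-2te^{N\Psi})g$ has $\Ric>0$ on $C$.
\end{lemma}

\begin{proof}
For $u=e^{N\Psi}$ we have
\[
Du=Nu\left(D\Psi+N\bigl(2\,d\Psi\otimes d\Psi+|d\Psi|^2g\bigr)\right).
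\]
Near the critical set, $D\Psi>0$. Elsewhere on $C$, the second term dominates for large $N$. Now use \eqref{conf}.
\end{proof}

\begin{prop}\label{round}
For every finite $\Gamma\subset O(4)$ that acts freely on $S^3$ and every $\delta\in(0,1)$, the round $S^3/\Gamma$ has a smooth $\delta$-cap.
\end{prop}

\begin{proof}
We use induction on $|\Gamma|$. For the trivial group, take a rotationally symmetric disc with a suitable concave warping function. Otherwise, by Lemma \ref{point} and the induction hypothesis, it suffices to find a $\delta$-cap all of whose isotropy groups have order less than $|\Gamma|$. After conjugating in $O(4)$, we may assume that $\Gamma\subset U(2)$; see the appendix of \cite{Zhou}.

\smallskip
\emph{Case 1: $\Gamma$ is not cyclic.} Let $k$ be the order of the group of scalar matrices in $\Gamma$. If $k=1$, then $\Gamma$ embeds in $PU(2)=SO(3)$. Every noncyclic finite subgroup of $SO(3)$ contains an involution, and the only free linear involution of $S^3$ is $-I$. This is a contradiction, so $k\geq2$.

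Let $H$ be the unit Hopf field on $S^3$, with dual form $\omega$, and write the round metric as $\omega^2+h^\perp$. The Eguchi--Hanson metric \cite{EH} is
\[
g=\frac{d\varrho^2}{1-\varrho^{-4}}+\varrho^2(1-\varrho^{-4})\,\omega^2+\varrho^2h^\perp,\qquad\varrho>1.
\]
It is Ricci-flat and $U(2)$-invariant. On the quotient by $\pm I$ it extends smoothly over a $2$-sphere $S=\{\varrho=1\}$, which is the fixed set of the field $\xi=H/2$ of period $2\pi$. On the quotient by $\Z_k$, the field $\xi$ has period $2\pi\beta$, where
\[
\beta=2/k\leq1.
\]

The function $\Psi=\varrho^2$ is critical only along $S$, where it has a minimum that is nondegenerate in the normal directions. Fix a large $R$. On $\{\varrho\leq R\}$, apply Lemma \ref{positive} and then Proposition \ref{smooth} with $\sigma=|\xi|^2$. We obtain a smooth $U(2)$-invariant metric with $\Ric>0$ on the disc bundle over $S$ with boundary $S^3/\Z_k$. Near the boundary it is as close to $g$ as we wish.

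The group $\Gamma/\Z_k$ acts freely off $S$ and acts effectively by rotations on $S$. So the quotient $W_R$ has finitely many singular points, each of order at most $|\Gamma|/k$. As $R\to\infty$, the orbifolds $W_R$, with their metrics multiplied by $R^{-2}$, satisfy the hypotheses of Lemma \ref{collar}. This gives the required cap.

\smallskip
\emph{Case 2: $\Gamma$ is cyclic.} Then $\Gamma$ is generated by $\operatorname{diag}(e^{2\pi i/n},e^{2\pi i\ell/n})$, where $1\leq\ell<n$ and $\gcd(\ell,n)=1$. Use cylindrical coordinates $(\rho,\varphi,z)$ on $\R^3$. Let $r_\pm$ be the distances to the points $p_\pm$ of the axis with $z=\pm1$. Set
\[
m_+=\frac{\ell}{1+\ell},\qquad m_-=\frac1{1+\ell},
\]
\[
V=\frac{m_+}{2r_+}+\frac{m_-}{2r_-},\qquad A=\frac{m_+(z-1)}{2r_+}+\frac{m_-(z+1)}{2r_-}.
\]
The Gibbons--Hawking metric \cite{GH}
\[
g=V(d\rho^2+dz^2+\rho^2d\varphi^2)+V^{-1}(d\tau+A\,d\varphi)^2
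\]
is Ricci-flat and is invariant under translations of the $(\varphi,\tau)$-plane. On the three parts $z>1$, $|z|<1$, and $z<-1$ of the axis, the function $A$ is constant. The Killing fields $\partial_\varphi-A\partial_\tau$ that vanish there are, respectively,
\[
v_+=\partial_\varphi-\tfrac12\partial_\tau,\qquad v_0=\frac{v_++\ell v_-}{1+\ell},\qquad v_-=\partial_\varphi+\tfrac12\partial_\tau.
\]

We recall the standard local description of $g$. Away from the part $z\leq-1$ of the axis, divide the $(\varphi,\tau)$-plane by $2\pi(\Z v_++\Z v_0)$. Then $g$ extends smoothly over the axis, and $r_+$ is a smooth function. A neighborhood of $p_+$ is a ball in $\C^2$, with $v_+$ and $v_0$ rotating the two factors. The same holds at $p_-$ with $v_-$ and $v_0$. We call these the two auxiliary charts. Since $m_++m_-=1$, at infinity and modulo $2\pi(\Z v_++\Z v_-)$ the metric is smoothly asymptotic to the flat $\C^2$. Again $v_\pm$ rotate the two factors, and the Euclidean radius is $\varrho=\sqrt2(\rho^2+z^2)^{1/4}$.

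We divide instead by $2\pi\Lambda$, where
\[
\Lambda=\Z v_++\Z v_-+\Z e,\qquad e=\frac{v_++\ell v_-}{n}=\beta v_0,\qquad\beta=\frac{1+\ell}{n}\leq1.
\]
Collapse the circles generated by $v_+$, $e$, and $v_-$ over the three parts of the axis. The resulting space is asymptotic to $\C^2/\Gamma$. It has cone angle $2\pi\beta$ along the sphere $S$ that lies over the segment from $p_-$ to $p_+$.

The function $\Psi=r_++r_-$ is smooth in both auxiliary charts. Its critical set is $S$, where it attains its minimum, and
\[
\Delta_g\Psi=V^{-1}\left(\frac2{r_+}+\frac2{r_-}\right)\geq4.
\]
On $\{\varrho\leq R\}$, apply Lemma \ref{positive} and then Proposition \ref{smooth} with $\xi=v_0$ and $\sigma=|v_0|^2$. We do this in both charts with the same constants. The new metric is torus-invariant and has $\Ric>0$. It is smooth in the first chart modulo $2\pi(\Z v_++\Z e)$, and in the second modulo $2\pi(\Z v_-+\Z e)$.

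These two lattices have index $\ell$ and $1$ in $\Lambda$. The vectors $v_+$ and $e$ are primitive in $\Lambda$, so the group $\Lambda/(\Z v_++\Z e)$ acts freely in the first chart, except at $p_+$. We therefore have an orbifold with at most one singular point, of order $\ell<n$. As in Case 1, we rescale, let $R\to\infty$, and apply Lemma \ref{collar}.
\end{proof}

\begin{prop}\label{caps}
Every closed connected $3$-manifold $(Z,h)$ with $\sec>1$ has a smooth $\delta$-cap for every $\delta\in(0,1)$.
\end{prop}

\begin{proof}
Let $(N,g,u)$ be the expanding soliton asymptotic to $C(Z,h)$. It has $\Ric\geq0$ and $\Hess u>0$, so $Du>0$. By \eqref{conf}, an arbitrarily small conformal change gives $\Ric>0$ on any prescribed compact domain. Take the domains bounded by the cross sections of radius $R$ in the conical end, and multiply their metrics by $R^{-2}$. Lemma \ref{collar} gives a $\delta$-cap with at most one singular point. Lemma \ref{point} and Proposition \ref{round} remove this point.
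\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Choose $\delta<1$ so that $h_1=\delta^{-2}h$ still has $\sec>1$, and take a smooth $\delta$-cap of $(Z,h_1)$. Extend its warping function to a concave function on a half-line whose slope is eventually equal to $\delta$. By \eqref{warp}, the resulting complete manifold has $\Ric\geq0$. Its end is isometric to that of $C(Z,\delta^2h_1)=C(Z,h)$.
\end{proof}

\section{Definition of the Metric}\label{s6}

Let $X$ be as in Part 2 of Theorem \ref{A}, and fix $\kappa>\max\{0,K/3\}$. Let $\Sigma_j$ be the set of points whose isotropy group has a fixed subspace of dimension $j$. Since the isotropy groups preserve orientation, the singular set is $\Sigma_0\cup\Sigma_1\cup\Sigma_2$, and its strata are as follows.
\begin{itemize}
\item $\Sigma_0$ is finite.
\item $\Sigma_1$ is a finite union of geodesic arcs and circles, with isotropy groups in $SO(3)$.
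\item $\Sigma_2$ is a totally geodesic surface. On each component the isotropy group is a group $\Z_m$ of normal rotations, so the cone angle is $2\pi\beta$ with $\beta=1/m$.
\end{itemize}
Choose a finite set $P$, with $\Sigma_0\subset P\subset\Sigma_0\cup\Sigma_1$, that cuts $\Sigma_1$ into open arcs of length less than $\pi/\sqrt\kappa$. For $p\in P$, let $(Z_p,h_p)$ be the quotient of the unit $S^3$ by the isotropy group of $p$. For an arc $c$ with isotropy group $G$, let $k_c$ be the round metric on $S^2/G$. The underlying space of $S^2/G$ is a $2$-sphere.

\begin{prop}\label{normal}
There is a metric on $X$ with $\Ric>K$, whose bi-Lipschitz distortion from the given metric is arbitrarily close to $1$, that has the following properties.
\begin{enumerate}
\item Each $p\in P$ has a neighborhood $U_p$ on which the metric is $dr^2+f_p(r)^2h_p$. Near $r=0$ we have $f_p=\delta\sn_\kappa$, for some $\delta<1$.
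\item The arcs $c$ have disjoint neighborhoods $U_c=(0,L_c)\times B_c$ on which the metric is
\[
dt^2+f_c(t)^2g_c,\qquad g_c=d\varrho^2+\sin^2\!\varrho\;k_c.
\]
Here $B_c=\{\varrho<\varrho_0\}$. Near an endpoint $p$ of $c$, this is the description in Part 1, restricted to the ball $B_c\subset Z_p$ about the direction of $c$.
\item Near $\Sigma_2$, the metric is invariant under the locally defined rotations about $\Sigma_2$. In $U_p$ and $U_c$ these rotations are induced by rotations of the fibers $Z_p$ and $B_c$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in uniformizing charts and use the equivariance in Lemma \ref{jet}. First apply that lemma at each $p\in P$, in normal coordinates, to give the metric constant curvature $\kappa$ near $p$. The arcs remain geodesics of the same length.

Next let $c$ be an arc of length $L<\pi/\sqrt\kappa$. The function $\min\{\sn_\kappa(t),\sn_\kappa(L-t)\}$ has a concave corner at $L/2$. Convolution with an even kernel multiplies solutions of $f''+\kappa f=0$ by a constant. So after convolving with a narrow nonnegative even kernel and dividing by this constant, we obtain a smooth function $f$ that is symmetric about $L/2$, is unchanged near the endpoints, and satisfies $f''+\kappa f\leq0$. On $[0,L/2]$ we have $f'\geq0$, so $(f')^2+\kappa f^2$ is nonincreasing there. Hence $(f')^2+\kappa f^2\leq1$ on $[0,L]$.

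By \eqref{warp}, the model $dt^2+f^2g_{S^3}$ has $\sec\geq\kappa$. Fix $o\in S^3$, and use Fermi coordinates to identify a neighborhood of the geodesic $(0,L)\times\{o\}$ in the model with a uniformized neighborhood of $c$. The two metrics agree to first order along $c$. They are equal near the ends of $c$, where both have constant curvature $\kappa$. The model is invariant under the normal action of $O(3)$. So Lemma \ref{jet} lets us use the model metric near $c$.

The metric is now invariant under the rotations about $\Sigma_2$, except over a compact part of $\Sigma_2$. Since $\Sigma_2$ is totally geodesic, the $1$-jet of the metric along $\Sigma_2$ is rotation-invariant in Fermi coordinates. Let $g_1$ be the average of the metric over the normal rotations. It has the same $1$-jet along $\Sigma_2$. Its Ricci tensor along $\Sigma_2$ is the average of the original Ricci tensor, and so it exceeds $K$. Apply Lemma \ref{jet} once more, and shrink the neighborhoods $U_p$ and $U_c$ if necessary.

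Finally, narrow the cone at each $p\in P$. This changes $f_p$ and the functions $f_c$ in the same way, and it preserves the rotational symmetry.
\end{proof}

Choose $\eta>0$ with $1-\eta>\delta^2$ and with the following property:
\begin{equation}\label{margin}
\begin{gathered}
\text{the metrics in Parts 1 and 2 of Proposition \ref{normal} still have $\Ric>K$}\\
\text{if $h_p$ and $g_c$ are replaced by any metrics with $\sec\geq1-\eta$.}
\end{gathered}
\end{equation}
Such an $\eta$ exists by \eqref{warp}. Indeed, where the warping function is $\delta\sn_\kappa$, the new metric has $\sec\geq\kappa$. The remaining values of $r$ and $t$ lie in compact intervals, after we shrink $U_p$ slightly, and there the inequality $\Ric>K$ has a positive margin.

We now remove the singularities in four steps. Whenever we change the metric on $B_c$, we make the same change in every fiber of $U_c$ and in the links $Z_p$ at both ends of $c$. This preserves the warped product structures on $U_c$ and $U_p$.

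\smallskip
\emph{Step 1.} Narrow each cone $(B_c,g_c)$ at its apex, keeping $\sec>1-\eta$. Near the apex the metric becomes
\[
d\varrho^2+\sin^2\!\varrho\;k_c',
\]
where $k_c'$ is a multiple of $k_c$ with constant curvature greater than $1$.

\smallskip
\emph{Step 2.} Near $\Sigma_2$, let $\xi$ be the generator of the rotations, normalized to have period $2\pi$ in uniformizing charts. It is defined up to sign. Choose $\sigma$ as in Section \ref{s3}, subject to the following conditions.
\begin{itemize}
\item Near the apex of $B_c$, it depends only on the point of $S^2/G$.
\item On $U_c$, it depends only on the point of $B_c$.
\item On $U_p$, it depends only on the point of $Z_p$.
\end{itemize}
To obtain $\sigma$, choose it first near the cone points of $S^2/G$. Then use invariant partitions of unity to extend it successively along the singular sets of $B_c$, of $Z_p$, and of $X$, shrinking $U_c$ and $U_p$ as needed.

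Replace the metric by the metric $g_F$ of \eqref{gF}, using on each component of $\Sigma_2$ its own value of $\beta$. This operation commutes with the formation of all of the warped products above. For example, on $U_c$,
\[
(dt^2+f_c^2g_c)_F=dt^2+f_c^2(g_c)_F.
\]

\smallskip
\emph{Step 3.} We will check that $(k_c')_F$ is a smooth metric on $S^2$ with curvature greater than $1$. Round off the apex of each $B_c$ by Lemma \ref{apex} below.

\smallskip
\emph{Step 4.} Remove the points of $P$ by Lemma \ref{insert}.

\begin{lemma}\label{apex}
Let $k$ be a smooth metric on $S^2$ with curvature greater than $1$. An arbitrarily small ball about the apex of $d\varrho^2+\sin^2\!\varrho\;k$ can be replaced by a disc of arbitrarily small diameter, so that the resulting metric is smooth and has $\sec\geq1$.
\end{lemma}

\begin{proof}
By Pogorelov's theorem, we may realize $k$ as a strictly convex surface in the sphere of unit directions at a point $o\in S^4$. The geodesics from $o$ in these directions sweep out a convex hypersurface with induced metric $d\varrho^2+\sin^2\!\varrho\;k$.

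In the central projection chart at $o$, this hypersurface is a convex cone. After a rotation, it is the graph of a convex function $\psi$ on $\R^3$ that is homogeneous of degree one and is smooth and positive away from $0$. Replace $\psi$ by $\mu\circ\psi$, where $\mu$ is smooth, convex, nondecreasing, constant near $0$, and equal to the identity outside a small interval. The new graph is smooth and convex. Central projection preserves convexity, so the Gauss equation gives $\sec\geq1$.
\end{proof}

\section{Analysis on the Total Space}\label{s7}

\begin{prop}\label{final}
The parameters in Steps 1--4 can be chosen so that the result is a closed smooth $4$-manifold with $\Ric>K$ that is arbitrarily close to $X$ in the Gromov--Hausdorff distance.
\end{prop}

\begin{proof}
After Step 1 we have $\Ric>K$, by \eqref{margin}. In Step 2 we choose $\epsilon$, and then $s$, small enough for three applications of Proposition \ref{smooth}.

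First apply Part 2 of that proposition to the surfaces $(S^2/G,k_c')$. It shows that $(k_c')_F$ is smooth and has curvature greater than $1$. By \eqref{warp}, the new metric on $B_c$ therefore has $\sec\geq1$ on a fixed neighborhood of the apex.

Next apply Part 2 to the links $Z_p$, outside smaller neighborhoods of the apexes. The distribution $\xi^\perp$ is integrable there, because near the singular curves the metric is a warped product with circle fibers. We conclude that the new metrics on all $Z_p$ and $B_c$ have $\sec\geq1-\eta$. By \eqref{margin}, we have $\Ric>K$ on all $U_p$ and $U_c$.

Finally, apply Part 1 to the complement of these neighborhoods. This set is compact, and it meets the singular set only in $\Sigma_2$. So after Step 2 we have $\Ric>K$ everywhere, and the metric is smooth away from $P\cup\Sigma_1$. The smooth structures in the three applications are compatible, since an isometry between smooth Riemannian manifolds is smooth.

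By Lemma \ref{apex}, Step 3 preserves the bound $\sec\geq1-\eta$ on the fibers. Hence it preserves $\Ric>K$, again by \eqref{margin}. The space is now a smooth manifold away from $P$. Near $p\in P$ its metric is
\[
dr^2+\delta^2\sn_\kappa^2(r)\,\tilde h_p,
\]
where $\tilde h_p$ is a smooth metric on a closed connected $3$-manifold and $\sec(\tilde h_p)\geq1-\eta>\delta^2$. Choose $\delta_1$ with $\delta/\sqrt{1-\eta}<\delta_1<1$, and set $h=(\delta/\delta_1)^2\tilde h_p$. Then $\sec_h>1$ and $\delta^2\tilde h_p=\delta_1^2h$. By Proposition \ref{caps}, $h$ has a smooth $\delta_1$-cap. So Lemma \ref{insert} applies in Step 4, and we obtain a closed smooth manifold with $\Ric>K$.

It remains to show that each step can be made to change distances by an arbitrarily small amount. Proposition \ref{normal} and Step 1 have bi-Lipschitz distortion arbitrarily close to $1$.

In each of Steps 2--4 there is a surjection from the new space to the old one with Lipschitz constant $1+o(1)$. In Step 2 it is the identity, because $F\geq1$. In Steps 3 and 4 it collapses each inserted disc or cap to the former apex and stretches a fixed surrounding annulus radially. Thus distances cannot decrease by more than $o(1)$.

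For the opposite inequality, choose a fine finite net of regular points. The singular set has codimension at least two, so these points can be joined by almost minimizing curves in the regular set. The new metrics converge to the old one uniformly along these curves. The net also remains fine in the new metric. In Step 2 this holds because $F\leq\max\beta^{-1}$. In Steps 3 and 4 it holds because the inserted discs and caps have small diameter, and from their boundaries we can move outward along radial geodesics. This proves the convergence.
\end{proof}

The metrics just constructed converge locally uniformly on the regular part of $X$, so their volumes are bounded below. Together with Subsection \ref{obs}, this completes the proof of Theorem \ref{A}.

\begin{proof}[Proof of Theorem \ref{B}]
Necessity was shown in Subsection \ref{obs}. Suppose that the link of each edge is a $2$-sphere. Then the link of each triangle is a circle of length $2\pi\beta$ with $\beta\leq1$, and the link of each vertex is a closed connected $3$-manifold. Let $\Sigma_j$ be the union of the open $j$-simplices, and choose $P$ as before. Let $h_p$ and $k_c$ be the spherical polyhedral metrics on the links. They have constant curvature $1$ on their regular parts.

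Near a point of $P$, the metric is obtained from the polar form of the metric of curvature $\kappa_0$ by substituting $h_p$ for $g_{S^3}$. Near an arc $c$, it is obtained from the cylindrical form by substituting $k_c$ for $g_{S^2}$. Perform the first two deformations in the proof of Proposition \ref{normal} on these smooth models, which have $\Ric=3\kappa_0>K$. The deformations are equivariant under $O(4)$ and $O(3)$, respectively. So they produce metrics of the forms
\[
dr^2+f^2g_{S^3}\qquad\text{and}\qquad\bar g+w^2g_{S^2},
\]
where $\bar g$ and $w$ are a metric and a function on the two-dimensional orbit space. Now substitute $h_p$ and $k_c$ back.

On the regular set, the result is locally isometric to the deformed smooth models, so it has $\Ric>K$. Along $\Sigma_2$, it is already obtained from a smooth rotation-invariant metric by changing the period to $2\pi\beta$. After narrowing at $P$, we have the conclusion of Proposition \ref{normal}. The rest of the proof used only this conclusion, the inequality $\beta\leq1$, and the fact that the links of the arcs are $2$-spheres. It therefore applies without change.
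\end{proof}

To prove Part 1 of Corollary \ref{D}, apply Theorem \ref{Cthm} to $S^3_\delta/\Gamma$, which has $\sec=\delta^{-2}>1$ for every $\delta<1$. For Part 2, let $\Gamma\subset SO(4)$ act on $S^4$ fixing the poles. By Theorem \ref{A}, the orbifold $S^4/\Gamma$ is a noncollapsed Ricci limit, and its tangent cone at either pole is $\R^4/\Gamma$. The converse was proved in Subsection \ref{obs}.

\end{document}
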